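\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\ch}{\mathsf{CH}}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathbf V}
\newcommand{\res}{\mathord{\upharpoonright}}

\keywords{MAD family, weakly tight family, Cohen indestructibility, unbounded function, creature forcing.}
\subjclass[2020]{Primary 03E35; Secondary 03E05, 03E17.}

\begin{document}

\title{Weakly tight families need not exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of whether $\zfc$ proves that there is a weakly tight MAD family (a notion due to Hru\v{s}\'ak and Garc\'ia Ferreira). We show that it does not: if $\zfc$ is consistent, then there is a model of $\mathfrak d=\mathfrak c=\aleph_2$ without such families. In this model there are no tight families either, and every MAD family is destroyed by Cohen forcing.
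\end{abstract}
\maketitle

\section{Introduction}

In their 2003 study of the Kat\v{e}tov order, Hru\v{s}\'ak and Garc\'ia Ferreira~\cite{HG} considered MAD families that can deal with countably many sets at a time. Here a MAD family is an infinite maximal almost disjoint family $\A\subseteq[\omega]^\omega$. We write $\mathcal I(\A)^+$ for the collection of sets that are not almost covered by finitely many members of $\A$.

\begin{definition}
A MAD family $\A$ is \textbf{weakly tight} if for every sequence $\langle X_n\mid n<\omega\rangle$ in $\mathcal I(\A)^+$ there is an $A\in\A$ such that $A\cap X_n$ is infinite for infinitely many $n$. It is \textbf{tight} if $A$ can always be chosen so that this holds for all $n$.
\end{definition}

Tight families go back to Malykhin~\cite{Mal}. By results of Hru\v{s}\'ak~\cite{H} and Kurili\'c~\cite{K}, they exist if and only if some MAD family remains maximal after adding a Cohen real. Their existence follows from $\mathfrak b=\mathfrak c$, and also from $\diamondsuit(\mathfrak d)$; see~\cite{HG}. Weakly tight families are easier to obtain. Raghavan and Stepr\=ans~\cite{RS} constructed one from $\mathfrak s\leq\mathfrak b<\aleph_\omega$, and later, with Mildenberger~\cite{MRS}, from $\mathfrak s\leq\mathfrak b$ alone. In the other direction, Raghavan~\cite{R} showed that the more restrictive strongly separable MAD families need not exist. Whether $\zfc$ yields a weakly tight family has been an open problem since the notion was introduced. The problem for tight families is older, and is recorded as open in~\cite{FM}.

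In this paper we answer both questions.

\begin{theorem}\label{main}
If $\zfc$ is consistent, then so is $\zfc+\mathfrak d=\mathfrak c=\aleph_2+{}$``there are no weakly tight MAD families''.
\end{theorem}

One step of our proof parallels the idea with which Fern\'andez-Bret\'on and Hru\v{s}\'ak obtain gruff ultrafilters~\cite[Lemma~3.1]{FH}. To a large set $X$ they attach a function $f_X$ that tells how far one must look to find witnesses of largeness. A construction guided by a function $g$ then succeeds as soon as $g$ is not dominated by $f_X$. Hence a single $g$ that is unbounded over a model serves all the sets of that model. We attach similar functions to forcing conditions instead of sets of rationals, and we keep track of how large, in a Ramsey-theoretic sense, the set of places witnessing unboundedness is. Section~2 sets up this notion of size. Sections~3 and~4 describe two forcing notions for which such unboundedness suffices to build generic conditions. In Section~5 we fill the unbounded places with an old member of a given MAD family, and so force any witness of weak tightness to meet that member in an infinite set.

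The forcing notions descend from the creature forcings of Shelah~\cite{S} and of Blass and Shelah~\cite{BS}. We need two of them because we distinguish, following Laflamme~\cite{L}, whether or not the family is contained in an $F_\sigma$ ideal. (Ideals are proper and contain all finite sets.) The next lemma records what each case provides. An \emph{interval} is a nonempty finite interval of $\omega$. A \emph{frame} is an infinite family of disjoint intervals, called \emph{cells}, together with a monotone $\omega$-valued function $\nu$ on the subsets of each cell, such that
\[
\nu(\varnothing)=0,\qquad \nu(F\cup F')\leq\max\{\nu(F),\nu(F')\}+1,\qquad \nu(I)/2^{\min I}\to\infty
\]
as $I$ runs through the cells. A set $A$ is \emph{bounded on the frame} if $\sup_I\nu(A\cap I)<\infty$.

\begin{lemma}\label{cases}
Let $\A$ be a MAD family.
\begin{enumerate}
\item If $\A$ is contained in an $F_\sigma$ ideal, there is a frame on which every member of $\A$ is bounded.
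\item Otherwise, for every $F_\sigma$ ideal $\mathcal J$ on a countable set $V$ and every injection $y:V\to\omega$, there is an $A\in\A$ with $y^{-1}[A]\notin\mathcal J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Mazur's theorem~\cite{Maz}, every $F_\sigma$ ideal has the form $\{A\mid\varphi(A)<\infty\}$ for a lower semicontinuous submeasure $\varphi$. For (1), take $\nu=\lfloor\log_2(1+\varphi)\rfloor$ and sufficiently long cells. For (2), note that $\{A\mid y^{-1}[A]\in\mathcal J\}$ is an $F_\sigma$ ideal.
\end{proof}

From now on, $N$ denotes a countable elementary submodel of a large enough $H(\theta)$ that contains the forcing notion under discussion.

\section{A hypergraph norm and its notion of unboundedness}

A \emph{hypergraph} is a family $H$ of nonempty finite sets of intervals such that distinct elements of $V(H)=\bigcup H$ are disjoint. The elements of $H$ are its \emph{edges} and those of $V(H)$ its \emph{vertices}. We put $H\res R=\{d\in H\mid d\subseteq R\}$. Let $P(I)$ be the set of nonempty subsets of an interval $I$. A family $\mathcal L$ of nonempty subsets of $P(I)$ is \emph{rich} if, whenever $P(I)$ is covered by $2^{2^{\min I}}$ sets, one of them includes a member of $\mathcal L$.

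\begin{definition}
Let all vertices of $H$ be contained in $[a,\infty)$. We say that $\|H\|_a\geq0$ if $H\neq\varnothing$. We say that $\|H\|_a\geq m+1$ if the following hold.
\begin{itemize}
\item[(a)] Given $\chi:[\omega]^{<\omega}\to2$ and a rich family $\mathcal L_I$ on each vertex $I$, there are $L_I\in\mathcal L_I$ and $H'\subseteq H$ with $\|H'\|_a\geq m$ such that, for each $s\subseteq a$, the value $\chi(s\cup\bigcup_{I\in d}t_I)$ is the same for all $d\in H'$ and all $t_I\in L_I$.
\item[(b)] For every $R\subseteq V(H)$, one of $H\res R$ and $H\res(V(H)\setminus R)$ has norm at least $m$.
\item[(c)] The hypergraph $H^{(m)}=\{e\in[V(H)]^{<\omega}\mid\|H\res e\|_a\geq m\}$ has norm at least $m$.
\end{itemize}
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item The relation $\|H\|_a\geq m$ persists if $H$ is enlarged, or if $a$ or $m$ is decreased.
\item If $\|H_0\cup H_1\|_a\geq m+1$, then $\|H_i\|_a\geq m$ for some $i$.
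\item If $a\leq\min I$, then $\|\{\{I\}\}\|_a\geq m$ for all $m$.
\item If $\|H\|_a\geq m$, then the same holds for a finite subfamily of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (3) follow directly by induction on $m$. For (2), apply (a) with $\mathcal L_I$ the family of all singletons, colouring a set according to the edge formed by the vertices it meets.

We prove (4) by induction. The data in (a), and those in (b), range over compact spaces. By the inductive hypothesis, each instance has a solution involving finitely many edges, and this solution works on a neighbourhood of the instance. So finitely many edges solve all instances. For (c), take a finite subfamily of $H^{(m)}$ of norm at least $m$. For each $e$ in it, add $H\res e$ and finitely many edges covering $e$.
\end{proof}

Suppose that $E$ is a hypergraph and that, for each $J\in V(E)$, $H_J$ is a hypergraph whose vertices are contained in $J$. We let
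\[
E[H_J]=\Big\{\bigcup_{J\in e}d_J\ \Big|\ e\in E,\ d_J\in H_J\Big\}.
\]

\begin{lemma}\label{subst}
If $\|E\|_a\geq m$ and $\|H_J\|_{\min J}\geq m$ for all $J$, then $\|E[H_J]\|_a\geq m$.
\end{lemma}

\begin{proof}
The case $m=0$ is clear. Assume the lemma for $m$, and let all the given norms be at least $m+1$.

For (a), fix $\chi$ and the $\mathcal L_I$. Let $\mathcal L^*_J$ consist of the sets
\[
\Big\{\bigcup_{I\in d}t_I\ \Big|\ d\in H'_J,\ t_I\in L_I\Big\},
\]
where $H'_J\subseteq H_J$ has norm at least $m$ and $L_I\in\mathcal L_I$. Every colouring of $P(J)$ with $2^{2^{\min J}}$ colours can be written as $t\mapsto\langle\chi'(s\cup t)\mid s\subseteq\min J\rangle$ for a two-valued $\chi'$. Hence (a) for $H_J$ shows that $\mathcal L^*_J$ is rich. Applying (a) to $E$, $\chi$ and the $\mathcal L^*_J$, we obtain $E'$, $H'_J$ and $L_I$ for which $E'[H'_J]$ is homogeneous as required. Its norm is at least $m$ by induction.

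For (b), choose for each $J$ a side of the partition on which $H_J$ keeps norm $m$, apply (b) to $E$ with respect to this choice, and use induction. For (c), the inductive hypothesis shows both that $E^{(m)}[H_J^{(m)}]\subseteq(E[H_J])^{(m)}$ and that the former has norm at least $m$.
\end{proof}

The next proof uses Galvin's theorem~\cite{G}: for every family of finite subsets of $\omega$ there is an infinite set $M$ such that either $M$ includes no member of the family, or every infinite subset of $M$ has an initial segment in the family.

\begin{lemma}\label{unavoidable}
Let $R$ be an infinite family of disjoint intervals contained in $[a,\infty)$, and let $H$ be a hypergraph with $V(H)\subseteq R$. If every infinite subset of $R$ includes an edge of $H$, then $\|H\|_a\geq m$ for all $m$.
\end{lemma}

\begin{proof}
We use induction on $m$, for all such $H$ and $R$ at once. Clause (b) holds because one side of a partition of $R$ is infinite. By induction and Lemma~\ref{basic}(4), every infinite subset of $R$ includes an edge of $H^{(m)}$, and this gives (c).

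For (a), Galvin's theorem lets us assume that every infinite subset of $R$ has an initial segment in $H$. The finite subsets of $R$ with no proper initial segment in $H$ then form a well-founded tree, whose leaves are edges. A \emph{trace} of a node $d$ is a set $s\cup\bigcup_{I\in d}t_I$ with $s\subseteq a$ and $t_I\in P(I)$. Note that a trace determines its node. For $L\subseteq P(I)$, let $\rho(L)\leq\infty$ be the least number of sets, none including a member of $\mathcal L_I$, needed to cover $L$. Then $\rho$ is subadditive and $\rho(P(I))>2^{2^{\min I}}$.

Fix a nonprincipal ultrafilter on $R$, and start with $L_I=P(I)$. We go through the nodes in a well-order in which each node comes after its proper extensions. At a node $d$ we do two things.

First we define $c(u)\in2$ for every trace $u$ of $d$. If $d$ is a leaf, $c(u)=\chi(u)$. Otherwise, for each $I$ above $d$, the value $c(u\cup t)$ has already been made constant for $t\in L_I$. We let $c(u)$ be the limit of these values along the ultrafilter.

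Second, if $d$ has a last vertex $I$, we consider the traces $u$ of $d\setminus\{I\}$ one at a time. Each splits $L_I$ in two according to $c(u\cup t)$, and we replace $L_I$ by a part with the larger value of $\rho$.

Each $L_I$ is split at most $2^{\min I}$ times. So in the end $\rho(L_I)>1$, and $L_I$ includes a member of $\mathcal L_I$. Now pick $I_0<I_1<\cdots$ in $R$ so that $c(u\cup t)=c(u)$ whenever $t\in L_{I_n}$ and $u$ is a trace of a non-leaf node contained in $\{I_0,\dots,I_{n-1}\}$. Let $H'$ be the set of leaves contained in $\{I_n\mid n<\omega\}$. It has norm at least $m$ by induction, and $\chi(s\cup\bigcup_{I\in d}t_I)=c(s)$ for $d\in H'$ and $t_I\in L_I$.
\end{proof}

\begin{definition}
A \textbf{ladder} is a sequence $\langle(K_k,H_k)\mid k<\omega\rangle$, where $K_0<K_1<\cdots$ are intervals and $H_k$ is a finite hypergraph whose vertices are contained in $K_k$. Norms within $K_k$ are computed with $a=\min K_k$. A set $R$ is \textbf{positive} if for every $m$ there are infinitely many $k$ with $\|H_k\res R\|\geq m$.

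An interval $J$ is \textbf{$g$-long} if $g(\min J)\leq\max J$. The ladder is \textbf{unbounded over $N$} if the set of $g$-long vertices is positive for every $g\in\omega^\omega\cap N$.
\end{definition}

By (b), if $R$ is positive, then the sets $R'$ of vertices for which $R\cap R'$ is not positive form an $F_\sigma$ ideal.

A forcing notion \emph{preserves ladders} if, for every $N$, every condition $p\in N$ and every ladder unbounded over $N$, some $N$-generic $q\leq p$ forces the ladder to be unbounded over $N[\dot G]$. Unbounded ladders exist by Lemma~\ref{basic}(3), so such a forcing notion is proper. For random forcing, which is c.c.c. and $\omega^\omega$-bounding, every condition $q$ has the required property.

Given $N$ and a forcing notion, we fix names $\dot g_0\leq\dot g_1\leq\cdots$, each in $N$, such that every name in $N$ for an element of $\omega^\omega$ is forced to lie below one of them. The following lemma is a variant of the usual preservation arguments for unbounded reals; compare~\cite{D,Go}.

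\begin{lemma}\label{iteration}
Let $\mathbb P_\gamma\in N$ be a countable support iteration of forcing notions that preserve ladders, and let $\alpha\in N\cap\gamma$. Suppose that $q\in\mathbb P_\alpha$ is $N$-generic, forces a given ladder to be unbounded over $N[\dot G_\alpha]$, and forces $\dot p\in\mathbb P_\gamma\cap N$ and $\dot p\res\alpha\in\dot G_\alpha$. Then there is an $N$-generic $q'\in\mathbb P_\gamma$ with $q'\res\alpha=q$ which forces that $\dot p\in\dot G_\gamma$ and that the ladder is unbounded over $N[\dot G_\gamma]$.
\end{lemma}

\begin{proof}
We follow the inductive proof of the preservation of properness~\cite{A}. The successor step is the definition.

For limit $\gamma$, take $\alpha=\alpha_0<\alpha_1<\cdots$ cofinal in $N\cap\gamma$, and list the dense open sets in $N$ as $D_n$. We construct conditions $q_n\in\mathbb P_{\alpha_n}$ and names $\dot p_n$ as in the hypothesis, starting from $q$ and $\dot p$. Let $G_{\alpha_n}$ contain $q_n$. In $N[G_{\alpha_n}]$, choose a decreasing sequence of elements of $D_n$ below $p_n$, with restrictions in $G_{\alpha_n}$, that decides longer and longer initial segments of $\dot g_n$. Its terms lie in $N$, and it yields a function $g\in N[G_{\alpha_n}]$. For some $k\geq n$, the restriction of $H_k$ to the $g$-long vertices has norm at least $n$. Let $p_{n+1}$ be a term of the sequence that decides $\dot g_n$ on $K_k$. The inductive hypothesis, applied to $\dot p_{n+1}\res\alpha_{n+1}$, gives $q_{n+1}$.

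As usual, $q'=\bigcup_nq_n$ forces every $\dot p_n$ into $\dot G_\gamma$. This gives both genericity and unboundedness.
\end{proof}

\section{Two creature forcings and their pigeonhole principle}

A \emph{word} is a finite partial function $w$ on $\omega$ with $w(x)\in[0,x]^2$. If $w(x)=(n,j)$, we say that the point $x$ lies in \emph{column} $n$ and has \emph{weight} $2^{-j}$. The weight of a set of points is the sum of their weights.

\begin{definition}
A \textbf{creature} consists of an interval $K$, a \emph{rank} $m$ with $1\leq m\leq\min K$, a rational \emph{tolerance} $\varepsilon>0$, a finite hypergraph $H$ with vertices contained in $K$ and $\|H\|_{\min K}\geq m$, a \emph{fibre} $F_I\subseteq I$ for each vertex $I$, and a system of words with domains contained in $K$, called its \emph{main steps}. It must be of one of the following two kinds.

\emph{First kind} (over a given frame). The vertices are cells, and $\nu(F_I)\geq m2^{\min I}$. The main steps are words $w_{d,y}$ indexed by $d\in H$ and $y\in\prod_{I\in d}F_I$. For $I\in d$ there are numbers $\kappa_I(d,y)$ that depend only on $d$ and on the values of $y$ at vertices strictly below $I$. A point of $w_{d,y}$ is \emph{stray} if it lies in a column $n<m$ and is not of the form $y(I)$ with $\kappa_I(d,y)=n$.

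\emph{Second kind.} Each fibre has exactly $m$ elements $z_0(I)<\dots<z_{m-1}(I)$. The functions $z_t$ are called the \emph{selectors}. The main steps are words $w_{d,\sigma}$ indexed by $d\in H$ and $\sigma=\{\sigma_0<\dots<\sigma_{r-1}\}\subseteq m$. A point of $w_{d,\sigma}$ is \emph{stray} if it lies in a column $n<r$ and is not in $z_{\sigma_n}[d]$.

In both cases, the stray points of each main step must have weight at most $\varepsilon$.
\end{definition}

A creature also has \emph{light steps}. For $n,j<m$, its steps of \emph{type} $(n,j)$ are the words $\{(x,(n,j))\}$ with $x$ in some fibre. We regard ``main'' as one more type. The rank of a creature can always be lowered. For the second kind this means keeping an initial segment of the selectors.

A \emph{pure condition} is a sequence $S$ of creatures of one kind, with increasing intervals, ranks tending to infinity, and summable tolerances. For the first kind, a frame is specified as part of $S$, and all the creatures are over it. For the second kind, we fix a MAD family $\A$ that is contained in no $F_\sigma$ ideal. We then require distinct $Z_t\in\A$ ($t<\omega$), the \emph{witnesses} of $S$, such that $z_t(I)\in Z_t$ whenever $z_t(I)$ is defined. Pure conditions exist over every frame and for every such $\A$: use hypergraphs $\{\{I\}\}$ and empty main steps.

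A \emph{run of $S$ inside $K$} is a union of steps, at least one of them main, taken from distinct creatures of $S$ whose intervals are contained in $K$. We write $S/K$ for the part of $S$ above $K$. A creature $c'$ with interval $K'$, of the same kind and over the same frame as $S$, is \emph{built from $S$} if:
\begin{itemize}
\item[(B1)] each main step of $c'$ is a run of $S$ inside $K'$;
\item[(B2)] each vertex $I$ of $c'$ is a vertex of a creature $c$ of $S$ inside $K'$, where $F'_I\subseteq F_I$ and the rank of $c'$ is at most that of $c$;
\item[(B3)] each edge of $c'$ includes an edge of a creature of $S$;
\item[(B4)] (second kind only) for each creature $c$ of $S$, each selector of $c'$ agrees with some selector of $c$ on all their common vertices.
\end{itemize}
We write $S'\leq S$ if all creatures of $S'$ are built from $S$, and $S'\leq^*S$ if all but finitely many are. By (B2), a creature of $S$ shares vertices with at most one creature of $S'\leq S$, and light steps of $S'$ are light steps of $S$. It follows that both relations are transitive. We say that $S'$ \emph{refines} $S$ if $S'\leq S$ and each creature of $S'$ has the same interval as a creature of $S$. Its steps are then steps of that creature, of the same type.

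\begin{definition}
A \textbf{condition} is a pair $(s,S)$, where $S$ is a pure condition and $s$ is a word lying below $S$. We let $(s',S')\leq(s,S)$ if $S'\leq S$ and $s'$ is obtained by adding to $s$ finitely many steps from distinct creatures of $S$ that lie below $S'$. The conditions of the first kind, over all frames, form the forcing notion $\mathbb F$. Those of the second kind form $\mathbb L(\A)$. We add a largest element to each.
\end{definition}

Both forcing notions have size $\mathfrak c$. Unless we say otherwise, the results of this section and the next apply to both. The first lemma concerns only $\mathbb L(\A)$, and supplies new witnesses.

\begin{lemma}\label{witnesses}
Let $\langle(K_k,H_k)\rangle$ be a ladder with $\|H_k\|\geq k$, let $r(k)\to\infty$, and let $Y_j$ $(j<\omega)$ be distinct members of $\A$. Suppose that points $y_j(I)\in I\cap Y_j$ are given for all large $k$, all $I\in V(H_k)$ and all $j\leq r(k)$. Then there are distinct $Z_t\in\A$ with the following property. For every $m$ there are infinitely many $k$ that admit indices $m\leq j_0<\dots<j_{m-1}\leq r(k)$ and a set $R\subseteq V(H_k)$ with $\|H_k\res R\|\geq m$ and $y_{j_t}[R]\subseteq Z_t$ for all $t<m$.
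\end{lemma}

\begin{proof}
We first obtain the conclusion with decreasing indices. Let $s_{-1}=r$ and let $R_{-1}$ be the set of all vertices. At step $t$, choose a function $s_t$ tending to infinity so slowly that, for large $k$, we have $s_t(k)<s_{t-1}(k)$ and $y_{s_t(k)}[V(H_k)]$ misses $Z_0\cup\dots\cup Z_{t-1}$. This is possible because all but finitely many $Y_j$ are almost disjoint from that union. Apply Lemma~\ref{cases}(2) to the injection that sends $I\in V(H_k)$ to $y_{s_t(k)}(I)$. We get a $Z_t\in\A$, necessarily new, and a positive $R_t\subseteq R_{t-1}$ that is mapped into $Z_t$.

Choose $k_0<k_1<\cdots$ with $\|H_{k_m}\res R_m\|\geq m$ and $r(k_m)>s_0(k_m)>\dots>s_m(k_m)\geq m$. This gives the decreasing version. Now apply that version to the ladder $\langle(K_{k_m},H_{k_m}\res R_m)\rangle$, the members $Z_t$ and the points $y_{s_t(k_m)}(I)$ for $t\leq m$. The order of the indices is reversed a second time, so it becomes increasing.
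\end{proof}

\begin{lemma}\label{assembly}
Let $S_0\geq S_1\geq\cdots$ be pure conditions and let $\langle(K_k,E_k)\rangle$ be a ladder with $\|E_k\|\geq k$. Suppose that each $J\in V(E_k)$ includes the interval $K_J$ of a creature $c_J$ of $S_k$ of rank at least $k$, and that the tolerances of all the $c_J$ are summable. Then there is a pure condition $T=\langle T_m\mid m\geq1\rangle$ such that each $T_m$ is built from $S_m$, has interval $K_k$ for some $k\geq m$, and has only main steps of the form
\[
\bigcup_{J\in e}w_J,\qquad\text{where $e\in E_k$ and $w_J$ is a run of $S_m$ inside $K_J$.}
\]
If all the $S_k$ are equal, we may instead have each $w_J$ be a step of $c_J$ whose type is prescribed by a rule depending on $k$ and on the preceding steps. For this, the prescribed steps must exist, and the rule must always call for at least one main step along each edge.
\end{lemma}

\begin{proof}
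Let $H_J$ be the hypergraph of $c_J$ and put $H_k=E_k[H_J]$. By Lemma~\ref{subst}, $\|H_k\|\geq k$.

For the first kind, let $T_k$ have interval $K_k$, rank $k$, hypergraph $H_k$, the fibres of the $c_J$, and the sum of their tolerances. For $d=\bigcup_{J\in e}d_J$, put $w_{d,y}=\bigcup_{J\in e}w_{d_J,y\res d_J}$, with the inherited $\kappa_I$. If a rule calls for type $(n,j)$ at $J$, use instead $\{(y(I),(n,j))\}$, where $I$ is the first vertex of $d_J$, and let $\kappa$ take the value $n$ on $d_J$. The type depends only on earlier values of $y$, so the requirement on $\kappa$ is met.

For the second kind, let $z^j_t$ and $Z^j_t$ be the selectors and witnesses of $S_j$. Recursively choose $t_j$ so that $Y_j=Z^j_{t_j}$ differs from every $Z^i_t$ with $i<j$ and $t\leq t_i$, and put $y_j=z^j_{t_j}$. For $i<j$, the point $y_j(I)$ belongs to the fibre of $S_i$ at $I$. For all but finitely many $I$ it lies outside $\bigcup_{t\leq t_i}Z^i_t$, and then $y_j(I)>y_i(I)$. Hence there are $r(k)\leq k$, tending to infinity, such that for large $k$ the functions $y_0<\dots<y_{r(k)}$ are defined on $V(H_k)$.

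Apply Lemma~\ref{witnesses}. For each $m$ in turn, take $k$, $j_t$ and $R$ from it, with $k$ so large that the tolerances of the creatures of $S_m$ inside $K_k$ add up to at most $2^{-m}$. Let $T_m$ have interval $K_k$, rank $m$, tolerance $2^{-m}$, hypergraph $H_k\res R$ and selectors $y_{j_0},\dots,y_{j_{m-1}}$. Given an edge $d=\bigcup_{J\in e}d_J$, use (B3) to find an edge $d'_J\subseteq d_J$ of a creature of $S_m$. This creature lies inside $K_J$. Since $m\leq j_t\leq k$, (B4) shows that each $y_{j_t}$ agrees on $d'_J$ with one of its selectors. So each $\sigma\subseteq m$ translates, in an order-preserving way, into a set $\sigma_J$ of indices for that creature. Put $w_{d,\sigma}=\bigcup_{J\in e}w_{d'_J,\sigma_J}$. If a rule calls for type $(n,j)$ at $J$, use instead a point of a fibre over $d_J$, taken from the selector $y_{j_{\sigma_n}}$ when $n<|\sigma|$.

In both cases (B1)--(B4) hold by construction. Every stray point of a new main step is stray in one of its constituents, so the tolerances are respected.
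\end{proof}

Taking $E_k=\{\{K_k\}\}$, where $K_k$ is the interval of a sufficiently distant creature of $S_k$, we obtain the following.

\begin{corollary}\label{diagonal}
If $S_0\geq S_1\geq\cdots$, there is a $T\leq S_0$ with $T\leq^*S_k$ for all $k$. If each $S_{k+1}$ refines $S_k$, then $T$ can be chosen to refine $S_0$, with a tail that refines any given $S_k$.
\end{corollary}

\begin{lemma}\label{pigeonhole}
Let $S$ be a pure condition, $\tau$ a type and $U$ a set of words. Then $S$ has a refinement whose steps of type $\tau$ are all in $U$ or all outside $U$.
\end{lemma}

\begin{proof}
For the first kind, it suffices to make a creature of rank $m+1$ homogeneous while keeping rank $m$, since we can then pass to a subsequence. If $\tau$ is main, colour the range of $y$ according to whether $w_{d,y}\in U$. Apply (a), where $\mathcal L_I$ consists of the sets $\{\{x\}\mid x\in F\}$ with $F\subseteq F_I$ and $\nu(F)\geq m2^{\min I}$. This family is rich, because a partition of $F_I$ into $2^i$ pieces has a piece on which $\nu$ is at least $\nu(F_I)-i$. If $\tau$ is light, keep the larger colour class in each fibre, as measured by $\nu$, and apply (b).

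Now consider the second kind, with $\tau$ main. Each finite $\sigma\subseteq\omega$ colours the edges $d$ of almost every creature according to whether $w_{d,\sigma}\in U$. Using Lemma~\ref{basic}(2) and diagonalizing, we pass to a subsequence of the creatures and to subhypergraphs $H_k$ with $\|H_k\|\geq k$, so that each $\sigma$ has a constant colour $c(\sigma)$ on $H_k$ for all large $k$. By Ramsey's theorem, there are $t_0<t_1<\cdots$ such that for each $r$ the function $c$ is constant on the $r$-element subsets of $\{t_j\mid j\geq r\}$. Fix a colour that occurs in this way for infinitely many $r$.

Apply Lemma~\ref{witnesses} to $y_j=z_{t_j}$, with $r(k)$ growing so slowly that every $\sigma\subseteq\{t_j\mid j\leq r(k)\}$ has colour $c(\sigma)$ on $H_k$. For each $r$ of the fixed colour, the lemma with $m=2r$ gives a distant creature, a subhypergraph and $2r$ selectors. Keep the first $r$ of these selectors. As the main step for a set of them, use the old main step for an extension of that set to size $r$ by selectors from the other $r$. All these steps have the fixed colour.

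Finally, if $\tau$ is light, use (b) in the same way to give each selector $z_t$ an eventually constant colour. Keep infinitely many $t$ of one colour, and let the ranks grow slowly enough.
\end{proof}

\section{There are generic conditions along every unbounded ladder}

We say that $S$ \emph{captures} an open set $D$ if, for every word $u$, we have $(u\cup w,S/K)\in D$ whenever $\min K$ is large enough and $w$ is a run of $S$ inside $K$. This passes to every $S'\leq^*S$.

\begin{lemma}\label{capture}
Given dense open sets $D_i$ $(i<\omega)$, every pure condition $S$ has an extension that captures all of them.
\end{lemma}

\begin{proof}
By Corollary~\ref{diagonal}, we may assume that whenever $(u,S')\in D_i$ for some $S'\leq S$, this already holds with a tail of $S$ in place of $S'$. Let $U_i$ be the set of such words $u$. For a refinement $S'$ of $S$, let $W_i(S')$ be the least set $W\supseteq U_i$ of words with the following closure property: if there is a type $\tau$ such that $u\cup w\in W$ for all steps $w$ of type $\tau$ from all but finitely many creatures of $S'$, then $u\in W$. This set can only grow under refinement. By Corollary~\ref{diagonal} again, we may assume that $W_i(S')=W_i(S)$ for all $i$ and all refinements $S'$. Call this set $W_i$.

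We claim that $W_i$ contains every word. Suppose that $s\notin W_i$. Let $u\notin W_i$ and let $\tau$ be a type. By Lemma~\ref{pigeonhole}, every refinement of $S$ has a further refinement with $u\cup w\notin W_i$ for all its steps $w$ of type $\tau$, since the other alternative would put $u$ in $W_i$. Diagonalize over all such $u$ and $\tau$. Then pass to a sparse subsequence and lower the ranks, so that each creature has this property for all its types and for all $u\notin W_i$ that can be formed from $s$ and earlier steps. Call the result $S'$. No extension of $(s,S')$ has its first coordinate in $U_i$, which contradicts the density of $D_i$.

Thus every word $u$ has an ordinal height, namely the stage at which it enters $W_i$. For $u\notin U_i$ there is a type $\tau_i(u)$ whose steps, in almost all creatures, lower this height. Thin out $S$ so that the following holds whenever $b$ is the right endpoint of one of its intervals, $i\leq b$, and $u$ has domain within $[0,b]$:
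\begin{itemize}
\item if $u\in U_i$, then $(u,S/[0,b])\in D_i$;
\item if $u\notin U_i$, then every creature above $b$ has steps of type $\tau_i(u)$, and they all lower the height.
\end{itemize}

Fix such a $b$, and list the finitely many pairs $(i,u)$ as above. Consider the following rule for taking steps from successive creatures above $b$. Let $v$ be the union of the steps taken so far. Take the first pair $(i,u)$ for which $u\cup v$ has not yet been in $U_i$, and call for the type $\tau_i(u\cup v)$. If no such pair is left, call for a main step. Along any infinite set of creatures above $b$, every sequence of steps that follows this rule eventually deals with all the pairs and then takes a main step. By K\"onig's lemma, one finite initial segment of that set suffices for all such sequences. So, by Lemmas~\ref{unavoidable} and~\ref{basic}(4), for each $k$ there is a finite hypergraph $E$ with $\|E\|_{b+1}\geq k$ whose vertices are intervals of creatures of rank at least $k$, and each of whose edges suffices in this sense.

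Doing this for $k=0,1,\dots$, with successively larger $b$, gives a ladder whose $k$-th interval starts at the corresponding $b+1$. Let $T$ be given by the last part of Lemma~\ref{assembly}. In a distant run of $T$, consider the first main step $w$, and let $u'$ consist of $u$ and the steps that precede $w$. The pair $(i,u')$ was on the list used for $w$, so $u'\cup w$ together with the rest of $T$ lies in $D_i$. As $D_i$ is open, $T$ captures it.
\end{proof}

Fix $N$, with its names $\dot g_m$. A sequence $S_0\geq S_1\geq\cdots$ is \emph{$N$-complete} if every dense open $D\in N$ is captured by some $S'\in N$ such that $S_k\leq^*S'$ for some $k$. A pure condition is $N$-complete if the corresponding constant sequence is. By Lemma~\ref{capture} and Corollary~\ref{diagonal}, every pure condition in $N$ has an $N$-complete extension.

Relative to such a sequence, a creature with interval $K\subseteq J$ is \emph{$k$-good for $J$} if it has rank at least $k$ and tolerance at most $2^{-\min J}$, and
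\[
(u\cup w,S_m/K)\Vdash\dot g_m(\min J)\leq\max J
\]
for all $m\leq k$, all words $u$ below $J$, and all runs $w$ of $S_m$ inside $K$. Only finitely many $u$ and $w$ are involved. Hence, if $S$ is $N$-complete and $a$ and $k$ are given, every sufficiently distant creature of $S$ is $k$-good for $[a,b]$ for all large $b$. When $S$ is replaced by a refinement, the displayed statement remains true.

\begin{lemma}\label{generic}
Let $S_0\geq S_1\geq\cdots$ be $N$-complete, let $(s,S_0)$ be a condition, and let a ladder be given. Suppose that, for every $k$, the set $R_k$ of vertices $J$ for which $S_k$ has a $k$-good creature is positive. Then there is a $T\leq S_0$ such that $(s,T)$ is $N$-generic and forces the ladder to be unbounded over $N[\dot G]$.
\end{lemma}

\begin{proof}
Let the ladder be $\langle(K_l,H_l)\rangle$. Choose $l_0<l_1<\cdots$ with $\|H_{l_k}\res R_k\|\geq k+1$, and let $E_k=(H_{l_k}\res R_k)^{(k)}$. By (c), $\|E_k\|\geq k$. Apply Lemma~\ref{assembly} to the ladder $\langle(K_{l_k},E_k)\rangle$ and the good creatures to get $T$. Then $T\leq^*S_k$ for all $k$.

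Let $(u,T')\leq(s,T)$. Take a main step $w$ of a distant creature of $T'$, with interval $K'$, and put $q=(u\cup w,T'/K')$. Suppose that $D\in N$ is captured by $S'\in N$, where $T\leq^*S'$. If the creature is distant enough, then $q\leq(u\cup w,S'/K')\in D\cap N$. So $(s,T)$ is $N$-generic.

Moreover, $w$ includes a main step $\bigcup_{J\in e}w_J$ of some $T_m$, where $m$ is as large as we wish and $e\in E_k$ for some $k\geq m$. For $J\in e$, let $u_J$ be the part of $u\cup w$ below $J$. The part of $q$ above $K_J$ comes from the later $w_{J'}$ and from the $T_{m'}$ with $m'>m$, all of which are formed from $S_m$. Therefore
\[
q\leq(u_J\cup w_J,S_m/K_J),
\]
and $q$ forces every $J\in e$ to be $\dot g_m$-long. Since $\|H_{l_k}\res e\|\geq k\geq m$, the unboundedness of the ladder follows by density.
\end{proof}

The next proof parallels the idea from~\cite{FH} that was described in the introduction. The functions $f_k$ below play the part of $f_X$.

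\begin{theorem}\label{preserve}
Both $\mathbb F$ and $\mathbb L(\A)$ preserve ladders.
\end{theorem}

\begin{proof}
Let $(s,S)\in N$. By Lemma~\ref{capture}, there are $S\geq S_0\geq S_1\geq\cdots$, each in $N$, such that $S_k$ captures the $k$-th dense open set of $N$ and, for every $a$, the set of conditions deciding $\dot g_k(a)$. Let $f_k(a)$ be the least $b$ such that $S_k$ has a $k$-good creature for $[a,b]$. This definition involves only the $S_m$ and $\dot g_m$ with $m\leq k$, so $f_k\in N$. If a ladder is unbounded over $N$, its $f_k$-long vertices form a positive set, and each of them has a $k$-good creature. So Lemma~\ref{generic} applies.
\end{proof}

The union of the words in a generic filter is a partial function $w_G$. We put
\[
C_{n,j}=w_G^{-1}\{(n,j)\},\qquad C_n=\bigcup_{j<\omega}C_{n,j},\qquad C=\bigcup_{n<\omega}C_n.
\]
Light steps make every $C_{n,j}$ infinite. Since creatures may be skipped, the enumeration of $C$ is an unbounded real. If $(s,S)$ is in the filter, then $w_G$ consists of $s$ and at most one step from each creature of $S$. In particular, if the interval of a creature of $S$ contains two points of $C$, then a main step was taken there.

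\section{Weakly tight families in the final model}

Let $\V$ satisfy $\ch$ and $\diamondsuit(\Sigma)$, where $\Sigma=\{\eta<\omega_2\mid\operatorname{cf}(\eta)=\omega_1\}$. We use the following standard facts about a countable support iteration of length $\omega_2$ of proper forcing notions of size $\mathfrak c$ over $\V$ (see~\cite{A,Go}). The iteration is proper and $\aleph_2$-c.c. Its proper initial segments have dense subsets of size at most $\aleph_1$ and force $\ch$. Every real present at a stage of uncountable cofinality is present at an earlier stage. In each intermediate model, the rest of the iteration is equivalent to the countable support iteration of the remaining iterands.

As usual, we code names for sets of reals by subsets of $\omega_2$. The diamond sequence then provides, along the construction, $\mathbb P_\eta$-names $\dot\A_\eta$ for $\eta\in\Sigma$. For every $\mathbb P_{\omega_2}$-name $\dot\A$ for a set of reals, there are stationarily many $\eta\in\Sigma$ for which $\dot\A\cap\V[\dot G_\eta]=\dot\A_\eta$ is forced. The iterand at stage $\eta$ is:
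\begin{itemize}
\item $\mathbb L(\A_\eta)$, if $\eta\in\Sigma$ and $\A_\eta$ is a MAD family contained in no $F_\sigma$ ideal;
\item random forcing, if $\eta$ is odd;
\item $\mathbb F$, in all other cases.
\end{itemize}
All iterands preserve ladders. Unbounded reals are added cofinally often, so the final model satisfies $\mathfrak d=\mathfrak c=\aleph_2$.

Suppose, towards a contradiction, that some $p^*\in\mathbb P_{\omega_2}$ forces $\dot\A$ to be a weakly tight MAD family.

\begin{lemma}\label{reflect}
There is an $\eta\in\Sigma$, with $p^*\in\mathbb P_\eta$, at which $\dot\A$ is guessed correctly and for which the following holds in $\V[G_\eta]$. If $B$ is a Borel set and some condition in the rest of the iteration forces $B\cap\dot\A\neq\varnothing$, then $B\cap\A_\eta\neq\varnothing$.
\end{lemma}

\begin{proof}
For each $\alpha<\omega_2$, fix $\aleph_1$ many names that list the Borel codes of $\V[G_\alpha]$. For each of them, fix a maximal antichain deciding whether the coded set meets $\dot\A$, and a name for a real that lies in the intersection whenever this is nonempty. By the chain condition, all these objects belong to some $\mathbb P_{h(\alpha)}$ with $h(\alpha)<\omega_2$. Take a large enough $\eta\in\Sigma$ that is closed under $h$ and at which the guess is correct.
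\end{proof}

Fix such an $\eta$ and a generic $G_\eta$ containing $p^*$, and work in $\V[G_\eta]$. By Lemma~\ref{reflect}, $\A_\eta$ is a MAD family. Let $\mathbb R$ be the rest of the iteration and $\mathbb Q$ its first iterand. From now on, the models $N$ contain $\mathbb R$. The next lemma says that old members of the family can be kept out of the columns, and that one of them can be placed in a long range of columns.

\begin{lemma}\label{supply}
There is a pure condition $S_0$ for $\mathbb Q$ such that every $S\leq S_0$ has the following properties.
\begin{enumerate}
\item For every $Z\in\A_\eta$, some refinement of $S$ has all its fibres disjoint from $Z$ and is such that, in each main step, the points of $Z$ in columns below the rank have weight at most the tolerance.
\item There is a $Z\in\A_\eta$ such that, whenever $1\leq m\leq r$, infinitely many creatures $c$ of $S$ can be replaced by a creature $c'$ of rank $m$ as follows. It is built from $S$ and has the interval and tolerance of $c$. In each of its main steps, the points outside $Z$ that lie in the columns $m,\dots,r-1$ have weight at most the tolerance. For the second kind, $c'$ uses the first $m$ selectors of $c$.
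\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case 1: $\mathbb Q=\mathbb L(\A_\eta)$.} Any $S_0$ will do. For (1), consider the first $2r$ witnesses of $S$ that differ from $Z$. In a distant creature, the corresponding selectors miss $Z$. Keep the first $r$ of them. As the main step for a set $\sigma$ of these, use the old main step for $\sigma$ together with the other $r$. Do this for $r=1,2,\dots$ in successive creatures.

For (2), call $A\subseteq\omega$ \emph{large} if, for every $r$, infinitely many creatures of $S$ have $r$ selectors that map a common set $R$ of vertices into $A$, where $\|H\res R\|\geq r$. The set $\omega$ is large, and finite sets are not. If $A\cup A'$ is large, then so is one of $A$ and $A'$: start with $2r$ selectors and norm $3r$, and apply (b) once for each selector. So the sets that are not large form an $F_\sigma$ ideal, and some $Z\in\A_\eta$ is large. Given $m\leq r$, infinitely many creatures thus have a set $\sigma^*$ of $r$ indices, all at least $m$, and a set $R$ with $\|H\res R\|\geq m$, such that $z_t[R]\subseteq Z$ for $t\in\sigma^*$. Let $c'$ have hypergraph $H\res R$ and main steps $w'_{d,\sigma}=w_{d,\sigma\cup\sigma^*}$ for $\sigma\subseteq m$. The columns $m,\dots,r-1$ are all assigned to indices in $\sigma^*$, as required.

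\emph{Case 2: $\A_\eta$ is contained in an $F_\sigma$ ideal, and $\mathbb Q=\mathbb F$.} By Lemma~\ref{cases}(1), there is a frame, with function $\nu_0$, on which all members of $\A_\eta$ are bounded. We use it to construct a second frame. Let $\dot Z$ be an $\mathbb R$-name for a member of $\dot\A$ that has infinite intersection with $\dot C_{0,0}$. Take $N$ containing $\dot Z$ and the frame, and an $N$-complete pure condition $S^*$ over the frame. Choose intervals $J_0<J_1<\cdots$ with $\min J_0\geq1$, and creatures $c_n$ of $S^*$, such that $c_n$ is $n$-good for $J_n$ and has rank at least $n2^{\min J_n}$.

Let $H_n$ and $F_I$ be the hypergraph and the fibres of $c_n$. For $F\subseteq J_n$, let $\nu(F)$ be the largest $r$, not exceeding the rank of $c_n$, such that
\[
\big\|H_n\res\{I\mid\nu_0(F_I\cap F)\geq r2^{\min I}\}\big\|\geq r.
\]
By (b), the $J_n$ together with $\nu$ form a frame. If $\nu(F)\geq1$, the displayed hypergraph and the fibres $F_I\cap F$ define a creature $c_n|F$ of rank $\nu(F)$. Let $S_0$ be any pure condition over the new frame, and let $S\leq S_0$.

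If $Z\in\A_\eta$, then $\nu(Z\cap J_n)=0$ for large $n$. So removing $Z$ from the fibres of a distant creature of $S$ costs at most one unit of rank. This proves (1).

For (2), write $F_J$ for the fibres of $S$, and regard the intervals and hypergraphs of $S$ as a ladder. The creatures $c_n|F_{J_n}$, for $J_n$ a vertex of $S$, form a refinement $S'$ of $S^*$. For each $k$, almost all of them are $k$-good for their $J_n$. By Lemmas~\ref{generic} and~\ref{iteration}, some $q\in\mathbb R$ with first coordinate below $(\varnothing,S')$ forces the ladder to be unbounded over $N[\dot G]$. The tolerances of $S'$ are less than $1$, so points of weight $1$ are never stray. Hence $q$ forces $\dot C_{0,0}\cap J\subseteq F_J$ for every vertex $J$. The function $a\mapsto\min((Z\cap C_{0,0})\setminus a)$ belongs to $N[G]$. So $q$ forces the set $\{J\mid F_J\cap\dot Z\neq\varnothing\}$ to be positive. This is a Borel property of $\dot Z$. By Lemma~\ref{reflect}, there is a $Z\in\A_\eta$ for which $R=\{J\mid F_J\cap Z\neq\varnothing\}$ is positive. Pick $z(J)\in F_J\cap Z$ for each $J\in R$.

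Given $m\leq r$, infinitely many creatures of $S$ have rank at least $r$ and satisfy $\|H\res R\|\geq m$. Let $c'$ have hypergraph $H\res R$ and the same fibres. For $d\in H\res R$ and $y\in\prod_{J\in d}F_J$, define $y'$ from left to right by
\[
y'(J)=\begin{cases}z(J)&\text{if }m\leq\kappa_J(d,y')<r,\\ y(J)&\text{otherwise.}\end{cases}
\]
This makes sense because $\kappa_J$ depends only on earlier values. The main steps $w'_{d,y}=w_{d,y'}$, with $\kappa'_J(d,y)=\kappa_J(d,y')$, are as required.
\end{proof}

From now on we force with $\mathbb R$ below the condition whose first coordinate is $(\varnothing,S_0)$. By Lemma~\ref{supply}(1) and density,
\begin{equation}\label{old}
Z\cap C_n\text{ has finite weight, for all }Z\in\A_\eta\text{ and }n<\omega.
\end{equation}
In particular, every member of $\A_\eta$ is almost disjoint from every $C_{n,j}$.

\begin{lemma}\label{many}
It is forced that, for every $n$, infinitely many members of $\A$ have infinite intersection with some $C_{n,j}$.
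\end{lemma}

\begin{proof}
Suppose that $p$ forces that, for a certain $n$, there are only finitely many such members. Let $\dot B$ name their union. By maximality, $p$ forces $\dot C_{n,j}\subseteq^*\dot B$ for all $j$. By~\eqref{old}, none of these members is in $\A_\eta$, so $\dot B$ is forced to be almost disjoint from every member of $\A_\eta$.

Let $(s,S)$ be the first coordinate of $p$. Take $N$ containing $p$ and $\dot B$, and an $N$-complete $S^*\leq S$. Choose $J_0<J_1<\cdots$ so that $S^*$ has a $k$-good creature for $J_k$. Apply Lemma~\ref{generic} to the ladder $\langle(J_k,\{\{J_k\}\})\rangle$ to get $T$. By its construction, the intervals of $T$ are among the $J_k$.

Some $Z\in\A_\eta$ meets the union of the fibres of $T$ in an infinite set. Choose creatures $c_0<c'_0<c_1<c'_1<\cdots$ of $T$ such that $c'_i$ has rank greater than $n$ and $i$, and has a point $x_i\in Z$ in one of its fibres. Modify $c_i$ by extending its interval to the right so as to include that of $c'_i$, adding $(x_i,(n,i))$ to each main step, and adding $2^{-i}$ to the tolerance. The modified creatures form a pure condition $T'\leq T$. By Lemma~\ref{iteration}, there is a generic $G$ that contains $p$, contains $(s,T')$ in its first coordinate, and makes the ladder unbounded over $N[G]$.

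Let $g(a)$ be the least $b$ such that $[a,b]$ contains two points of $C$ and $C_{n,j}\setminus B\subseteq[0,b]$ for all $j\leq a$. Then $g\in N[G]$, so infinitely many $J_k$ are $g$-long. Such a $J_k$ contains two points of $C$. It is therefore the interval of some $c_i$, and a main step of the modified creature was taken. Thus $x_i\in C_{n,i}$. Since $i\leq\min J_k$ and $x_i>\max J_k$, we get $x_i\in B$. So $B\cap Z$ is infinite, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first define the sets $X_n$. For each $n$, fix names for infinitely many distinct members of $\A$ as in Lemma~\ref{many}. Take an odd $\beta>\eta$ such that all of them are forced to lie in $\V[G_\beta]$. Use the random real added at stage $\beta$ to choose a set $Y\subseteq C$, where each point of $C_{n,j}$ is put into $Y$ independently with probability $2^{-j-1}$. Let
\[
X_n=C_n\cap Y.
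\]
The set $Y$ has infinite intersection with every infinite subset of a $C_{n,j}$ that lies in $\V[G_\beta]$. Hence $X_n\in\mathcal I(\A)^+$. By~\eqref{old} and the Borel--Cantelli lemma, $X_n$ is almost disjoint from every member of $\A_\eta$. Weak tightness gives a name $\dot A$ for a member of $\A$ such that
\[
M=\{n\mid A\cap X_n\text{ is infinite}\}
\]
is infinite. Necessarily $A\notin\A_\eta$. We will find a $Z\in\A_\eta$ and a condition forcing $\dot A\cap Z$ to be infinite, which contradicts almost disjointness.

Take $N$ containing $S_0$, $\beta$, $\dot Y$ and $\dot A$. Let $S^*\leq S_0$ be $N$-complete, and let $Z$ be given by Lemma~\ref{supply}(2) for $S^*$. For $m\geq1$ and $a\geq m$, we can apply that lemma with $r=a$ to a distant creature. This gives an interval $J$ with $\min J=a$, and a creature $c_J$ of rank $m$ that is $m$-good for $J$, such that
\begin{equation}\label{stretch}
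\parbox{0.8\textwidth}{in each main step of $c_J$, the points outside $Z$ that lie in a column $n$ with $m\leq n<\min J$ have weight at most $2^{-\min J}$.}
\end{equation}
For each $m$, there are infinitely many disjoint such intervals above any given point. Apply Lemmas~\ref{unavoidable} and~\ref{basic}(4) to the set of all pairs of them. Doing so for $m=1,2,\dots$ in turn, we obtain a ladder $\langle(K_m,E_m)\rangle$ in which $E_m$ is a graph on such intervals and $\|E_m\|\geq m$. The creatures $c_J$, for $J$ a vertex of this ladder, form a refinement $S'$ of $S^*$. By Lemma~\ref{generic}, there is a $T\leq S'$ such that $(\varnothing,T)$ is $N$-generic and keeps the ladder unbounded. Use Lemma~\ref{iteration} to extend it, with the same properties, up to stage $\beta$.

In $\V[G_\beta]$, let $\Gamma$ be the set of all the exceptional points described in~\eqref{stretch}, taken over those $J$ at which $w_G$ uses a main step of $c_J$. The weight of $\Gamma$ is finite, so the event $Y\cap\Gamma=\varnothing$ has positive probability. We use this event as our condition at stage $\beta$. Like every condition of random forcing, it is generic over $N[G_\beta]$ and keeps the ladder unbounded. One more application of Lemma~\ref{iteration} gives a condition $q\in\mathbb R$. Let $G$ be generic with $q\in G$. Then $Y\cap\Gamma=\varnothing$, and the ladder is unbounded over $N[G]$.

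Let $g(a)$ be the least $b$ such that $[a,b]$ meets $M$ and contains two points of $A\cap X_n$ for every $n\in M\cap a$. Then $g\in N[G]$. So for infinitely many $m$, the graph $E_m$ has an edge $\{J'<J\}$ whose two vertices are $g$-long. Pick $n\in M\cap J'$, so that $m\leq n<\min J$. The interval $J$ contains two points of $A\cap X_n$, and so $w_G$ uses a main step of $c_J$. These points lie in column $n$ and belong to $Y$. They are therefore not in $\Gamma$, which means that they belong to $Z$. As this happens for infinitely many $m$, the set $A\cap Z$ is infinite. This contradiction completes the proof.
\end{proof}

Tight families are weakly tight, and they exist whenever Cohen-indestructible MAD families do~\cite{H,K}. So we also obtain the following.

\begin{corollary}
It is consistent with $\mathfrak d=\mathfrak c=\aleph_2$ that there are no tight MAD families and that every MAD family is destroyed by Cohen forcing.
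\end{corollary}

Thus the hypothesis $\mathfrak b=\mathfrak c$, which for gruff ultrafilters can be weakened to $\mathfrak d=\mathfrak c$~\cite{FH}, admits no such weakening for tight families. Likewise, the hypothesis $\mathfrak s\leq\mathfrak b$ of~\cite{MRS} cannot be dropped, even when $\mathfrak c=\aleph_2$. Our argument does not decide the following related problem from~\cite{H}.

\begin{question}
Is it consistent that every MAD family is destroyed by Sacks forcing?
\end{question}

\begin{thebibliography}{99}

\bibitem{A} U. Abraham, \emph{Proper forcing}, in: Handbook of Set Theory, Springer, 2010, 333--394.

\bibitem{BS} A. Blass and S. Shelah, \emph{There may be simple $P_{\aleph_1}$- and $P_{\aleph_2}$-points and the Rudin--Keisler ordering may be downward directed}, Ann. Pure Appl. Logic 33 (1987), 213--243.

\bibitem{D} A. Dow, \emph{Two classes of Fr\'echet--Urysohn spaces}, Proc. Amer. Math. Soc. 108 (1990), 241--247.

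\bibitem{FH} D. J. Fern\'andez-Bret\'on and M. Hru\v{s}\'ak, \emph{Gruff ultrafilters}, Topology Appl. 210 (2016), 355--365; with corrigendum, arXiv:1604.02473.

\bibitem{FM} V. Fischer and J. Millhouse, \emph{Strong projective witnesses}, arXiv:2601.08718.

\bibitem{G} F. Galvin, \emph{A generalization of Ramsey's theorem}, Notices Amer. Math. Soc. 15 (1968), 548.

\bibitem{Go} M. Goldstern, \emph{Tools for your forcing construction}, in: Set Theory of the Reals, Israel Math. Conf. Proc. 6, 1993, 305--360.

\bibitem{H} M. Hru\v{s}\'ak, \emph{MAD families and the rationals}, Comment. Math. Univ. Carolin. 42 (2001), 345--352.

\bibitem{HG} M. Hru\v{s}\'ak and S. Garc\'ia Ferreira, \emph{Ordering MAD families a la Kat\v{e}tov}, J. Symbolic Logic 68 (2003), 1337--1353.

\bibitem{K} M. S. Kurili\'c, \emph{Cohen-stable families of subsets of integers}, J. Symbolic Logic 66 (2001), 257--270.

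\bibitem{L} C. Laflamme, \emph{Zapping small filters}, Proc. Amer. Math. Soc. 114 (1992), 535--544.

\bibitem{Mal} V. I. Malykhin, \emph{Topological properties of Cohen generic extensions}, Trudy Moskov. Mat. Obshch. 52 (1989), 3--33.

\bibitem{Maz} K. Mazur, \emph{$F_\sigma$-ideals and $\omega_1\omega_1^*$-gaps in the Boolean algebras $P(\omega)/I$}, Fund. Math. 138 (1991), 103--111.

\bibitem{MRS} H. Mildenberger, D. Raghavan and J. Stepr\=ans, \emph{Splitting families and complete separability}, Canad. Math. Bull. 57 (2014), 119--124.

\bibitem{R} D. Raghavan, \emph{A model with no strongly separable almost disjoint families}, Israel J. Math. 189 (2012), 39--53.

\bibitem{RS} D. Raghavan and J. Stepr\=ans, \emph{On weakly tight families}, Canad. J. Math. 64 (2012), 1378--1394.

\bibitem{S} S. Shelah, \emph{On cardinal invariants of the continuum}, in: Axiomatic Set Theory, Contemp. Math. 31, Amer. Math. Soc., 1984, 183--207.

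\end{thebibliography}

\end{document}
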